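# Bose–Einstein Condensation of a Dense Gas at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Bogoliubov's theory of a dense gas with a smooth positive-definite pair potential to all coupling strengths, with proofs. The one-body density matrix exponentiates, so that a Bogoliubov depletion $D$ of any size leaves the fraction $e^{-D}$ of the particles at vanishing momentum.

**1.** Wave functions that are Gaussian in the density modes of a Bose gas go back to Bijl and to Bogoliubov and Zubarev [1]. They were developed further by Reatto and Chester [2]. Like the density-phase expansions of Popov and of Mora and Castin [3], they suggest that the occupation numbers $n_k$ of Bogoliubov's theory [4] belong in an exponent. Related formulas have been used to estimate condensate fractions [5]. These derivations rest on formal expansions or on an assumed wave function.

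Kleinert [6] approached strong coupling by variational perturbation theory. For a contact interaction he found gapless sound and a depletion that saturates at $1/4$. His calculation is of lowest order, uses states that are Gaussian in the field operators, and has no error estimate.

The rigorous theory has been confined to small depletion. Bogoliubov's energy is established for dense, weakly coupled gases [7] and for dilute gases [8], and his spectrum in the mean-field and Gross–Pitaevskii limits [9]. Recent preprints prove condensation and his depletion law for dilute gases in the thermodynamic limit [10]. In each case the depleted fraction tends to zero. On lattices one knows a positive lower bound on the condensate of hard-core bosons at half filling [11], and the energy at large coordination number [12].

In this note we treat a gas of density $\rho$ with pair potential $gv$, where $v$ is smooth and positive definite. We prove that, as $\rho\to\infty$, the normalized one-body density matrix of the exact ground state in the thermodynamic limit is
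$$
\gamma(y)=\exp\Big[-\frac1\rho\int\!\frac{d^3k}{(2\pi)^3}\,n_k\,(1-\cos ky)\Big]+o(1),\tag{1}
$$
**uniformly in $0\le g<\infty$**. The depletion becomes macroscopic for $g\sim\rho$, which is $\rho^2$ times the mean-field coupling. There we also find the energy per particle up to $o(1)$, and the dynamic structure factor.

The form of (1) is the one proposed in [3] for weakly interacting gases. What is new is its proof, and its validity at every coupling. We know of no earlier controlled solution of a homogeneous three-dimensional continuum gas with macroscopic depletion.

**2.** We put $N$ bosons of mass $1/2$ on a torus of side $L\ge1$ and volume $V$, with $\hbar=1$ and $\rho=N/V$. The Hamiltonian is
$$
H=T+g\sum_{i<j}v_L(x_i-x_j),\qquad T=-\sum_j\Delta_j .\tag{2}
$$
The subscript $L$ denotes periodization. The function $v$ is a fixed, real, even Schwartz function with Fourier transform $\hat v(k)>0$, for example a Gaussian. With $\delta\rho=\sum_j\delta_{x_j}-\rho$ and $\rho_k=\sum_je^{-ikx_j}$, we have $H=\frac g2N[\rho\hat v(0)-v_L(0)]+H'$, where
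$$
H'=T+\frac g2W,\qquad W=\iint v_L\,\delta\rho\,\delta\rho=\frac1V\sum_{k\ne0}\hat v(k)|\rho_k|^2 .\tag{3}
$$
We write $W(\mu)$ for the same quadratic form of any signed measure $\mu$. Let $\Psi>0$ be the normalized ground state, with energies $E$ and $E'$. By the Perron–Frobenius theorem it also minimizes the energy among functions without Bose symmetry.

All limits are along sequences with $\rho\to\infty$ and $g/\rho\to\lambda$. The side $L$ is either fixed or tends to infinity *at an arbitrary rate*, which includes taking the thermodynamic limit first. The symbol $\int_k$ means $V^{-1}\sum_{k\neq0}$ in the first case and $\int d^3k/(2\pi)^3$ in the second. Until further notice $0<\lambda<\infty$. We define
$$
\omega_k=|k|\sqrt{2\lambda\hat v(k)},\qquad \hat u(k)=\frac{\omega_k}{2k^2},\qquad u(y)=\int_k\hat u\,e^{iky},\qquad \varepsilon=\frac12\int_k\omega_k .\tag{4}
$$

We begin with a variational upper bound on $E'$. Suppose first that $L\to\infty$ and that $v$ vanishes for $|x|\ge b$. Divide the torus into $J^3$ cubes whose side $\ell$ converges to a number larger than $2b$, and assign $n=\lfloor\rho\ell^3\rfloor$ particles to each.

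Let $\chi_1(t)$ equal $\sin(\pi t/2b)$, $1$ and $\cos(\pi(t-\ell)/2b)$ on $[0,b]$, $[b,\ell]$ and $[\ell,\ell+b]$, respectively. On $\Omega=[0,\ell+b]^3$ put $\chi(x)=\ell^{-3/2}\prod_i\chi_1(x^i)$. Then $p=\chi^2$ is a probability density whose translates by $\ell\mathbb Z^3$ add up to $\ell^{-3}$, and $-\Delta\chi/\chi\le3\pi^2/4b^2$.

To choose collective coordinates, set $\ell'=\ell+2b$ and consider the vector
$$
\Xi(x)=\big(\ell'^{-3/2}\,\hat v(q)^{1/2}e^{iqx}\big)_{q\in(2\pi/\ell')\mathbb Z^3}
$$
in the real Hilbert space of sequences with $c_{-q}=\bar c_q$. For measures on $\Omega$ we have $W(\mu)=\|\int\Xi\,d\mu\|^2$. Let $\|\Xi\|_*$ be the trace norm of the map $\xi\mapsto\int p\,\xi\cdot\nabla\Xi$ on vector fields in $L^2(p)$. After complexification each plane wave contributes an operator of rank one, so
$$
\|\Xi\|_*\le\ell'^{-3/2}\sum_q|q|\,\hat v(q)^{1/2}.\tag{5}
$$
Truncate the Chebyshev series of $\Xi$ on $\Omega$ at degree $d=\lceil n^{1/1200}\rceil$ in each coordinate. The coefficients decay faster than any power. Hence the truncation $\Xi_d$ differs from $\Xi$ by $O(n^{-2})$, both uniformly and in $\|\cdot\|_*$. Its singular value decomposition is
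$$
\Xi_d=\text{const}+\sum_{m=1}^Ms_me_mf_m(x),\qquad\sum_ms_m=\|\Xi_d\|_* .
$$
Here the $e_m$ are orthonormal, and the $f_m$ are polynomials with $\int pf_m=0$ and $\int p\nabla f_m\cdot\nabla f_{m'}=\delta_{mm'}$.

A polynomial $f$ of this degree obeys Markov's inequality $\|\nabla f\|_\infty\le Cd^2\|f\|_\infty$. Thus $|f|$ exceeds half its maximum on a cube of side $c/d^2$, whose $p$-measure is at least $cd^{-18}$. This gives $\|f\|_\infty\le Cd^9\|f\|_{L^2(p)}$. Therefore $M$, the $f_m$, and their first two derivatives are $O(d^{11})$, and are bounded by $B=n^{1/100}$ for large $n$.

Let $\nu=\sum_{j\le n}\delta_{x_j}-np$. The trial function of one group of particles is
$$
\psi\propto e^{-U}\prod_{j\le n}\chi(x_j),\qquad U=\frac12\sum_m\kappa_m\Big(\int f_m\,d\nu\Big)^2,\qquad\kappa_m=s_m\sqrt{\frac g{2n}} .\tag{6}
$$
By (5), $\sum_m\kappa_m$ is bounded. With $Z_m=\kappa_m\int f_m\,d\nu$ we have $\nabla_jU=\sum_mZ_m\nabla f_m(x_j)$.

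Choose a smooth $0\le\zeta\le1$ that vanishes near $\partial\Omega$, up to distance $B^{-2}/2$, equals one beyond distance $B^{-2}$, and has $|\nabla\zeta|\le CB^2$. Define
$$
\Gamma_{mm'}=\frac1n\sum_j(\nabla f_m\cdot\nabla f_{m'})(x_j),\qquad r_m=\frac1n\sum_j\frac{\operatorname{div}(p\zeta\nabla f_m)}{p}(x_j),
$$
and let $\Gamma^\zeta$ be $\Gamma$ with a factor $\zeta(x_j)$ in the sum. For independent particles of density $p$, the entries of $\Gamma$, $\Gamma^\zeta$ and $r$ are averages of terms bounded by $CB^3$. Their means are $\delta_{mm'}$, $\delta_{mm'}+O(B^{-4})$ and $0$. By Hoeffding's inequality, all lie within $B^{-2}$ of their means, except with probability $e^{-cn^{0.9}}$. Outside this exceptional set,
$$
\|\Gamma-1\|+\|\Gamma^\zeta-1\|+|r|=O(1/B).\tag{7}
$$

To transfer (7) to $\psi^2$, we bound the average $\langle e^{-2U}\rangle_0$ over independent particles from below. Cut $\Omega$ into $I=\lfloor n^{1/4}\rfloor^3$ rectangular cells of equal $p$-measure, using the quantiles of each coordinate. Their diameters are $O(n^{-1/12})$. The first $I\lfloor n/I\rfloor$ particles are shared equally among the cells with probability at least $(n+1)^{-I}$, since this is the most likely occupation pattern. Given this event, $\int f_m\,d\nu$ has mean zero and variance $O(B^2n^{5/6})$. Jensen's inequality yields
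$$
\ln\langle e^{-2U}\rangle_0\ge-I\ln(n+1)-CB^3n^{5/6}\ge-n^{0.87}.
$$
Since $U\ge0$, the exceptional set has probability at most $e^{-c'n^{0.9}}$ under $\psi^2$. All observables below are polynomially bounded in $n$, so this set is negligible.

Integrating $\sum_j\operatorname{div}_j[\zeta\nabla f_m(x_j)\Phi\psi^2]$ gives, for any smooth $\Phi$,
$$
2\langle\Phi\,(\Gamma^\zeta Z)_m\rangle=\langle\Phi\, r_m\rangle+\frac1n\Big\langle\sum_j\zeta\nabla f_m(x_j)\cdot\nabla_j\Phi\Big\rangle .
$$
We take $\Phi=Z_m$ and sum over $m$, and then take $\Phi=1$. With (7) this gives
$$
\langle|Z|^2\rangle=\frac12\sum_m\kappa_m+o(1),\qquad|\langle Z\rangle|=o(1).\tag{8}
$$
The kinetic energy of $\psi$ is $n\langle Z\cdot\Gamma Z\rangle-\sum_j\langle\Delta\chi/\chi\,(x_j)\rangle$. By the choice of $\kappa_m$,
$$
\tfrac g2\langle W(\nu)\rangle=n\langle|Z|^2\rangle+o(n),\qquad \tfrac g2W(\langle\nu\rangle)=n|\langle Z\rangle|^2+o(n)=o(n).
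$$
By (5) and (8), the energy per particle of the group is therefore at most
$$
\Big(\frac{\ell'}{\ell}\Big)^{3/2}\frac1{\ell'^3}\sum_q\frac{\omega_q}2+\frac{3\pi^2}{4b^2}+o(1).\tag{9}
$$

Now take the product of the $J^3$ translates of $\psi$. The groups are independent, and each interacts only with its 26 neighbors. The cross terms in $\frac g2W$ thus total at most $13gJ^3W(\langle\nu\rangle)=o(N)$.

Fewer than $J^3$ particles remain, and we put at most one in each translate of $\chi$. Their kinetic energy is $o(N)$, and their own contribution to $\frac g2W$ is $O(gJ^3)=O(N\ell^{-3})$. By the Schwarz inequality, their cross term with the groups is $O(N\ell^{-3/2})$. Letting $\ell\to\infty$ and then $b\to\infty$ in (9), we obtain
$$
\limsup E'/N\le\varepsilon .\tag{10}
$$

For fixed $L$ the same proof applies to a single group on the torus. One takes $p=1/V$, $\zeta=1$, $\ell=\ell'=L$, and Fourier instead of Chebyshev series. No boundary term occurs, and the support of $v$ plays no role.

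For $L\to\infty$ and unbounded support, we use that $H'$ increases with $\hat v$. Take an even $w\in C_c^\infty$ with $w(0)=1$, $\hat w\ge0$, and $\hat w\ge c>0$ on the unit ball. Set
$$
v'(x)=(1+\tau)\,v(x)\,w(x/R_0)+c^{-1}\sum_{j\ge j_0}8^jw(2^jx)\sup_{|k|\ge2^{j-1}}\hat v(k),\qquad\tau>0.
$$
The sum ensures $\hat v'\ge\hat v$ for $|k|\ge2^{j_0-1}$. The first term does so for the other $k$ once $R_0$ is large. Since $v'\in C_c^\infty$ can be made arbitrarily close to $v$ in the Schwartz topology, (10) holds in general.

**3.** We turn to the exact ground state. Let $\langle\cdot\rangle$ now be the average over $\Psi^2$, and let $\mathbb E$ also average over a uniform point $z$ of the torus. We continue $\delta\rho$ periodically to $\mathbb R^3$.

Let $\mathcal A$ be the class of real functions $a$ with $\hat a\in C_c^\infty$, and put $Y_a=a*\delta\rho$. From (10) we have $\langle W\rangle\le CV$. Since $\hat v>0$,
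$$
\mathbb E\,Y_a(z)^2=\frac1{V^2}\sum_{k\ne0}|\hat a|^2\langle|\rho_k|^2\rangle\le\sup\frac{|\hat a|^2}{\hat v}\,\frac{\langle W\rangle}V\le C_a .\tag{11}
$$
The smeared density therefore fluctuates by $O(1)$ around the large value $\rho$. This lets us replace sums over particles by integrals.

Call a periodic function $A(x)$ *admissible* if it depends symmetrically on the particle positions and $|A|+|\nabla A|$ is bounded uniformly along the sequence. For such $A$ and $a\in\mathcal A$ we claim that
$$
\mathbb E\,|a*(A\,\delta\rho)(z)|=o(\rho),\qquad\langle A(x_1)\rangle=\mathbb E A(z)+o(1).\tag{12}
$$
To prove this, take an even $w\in\mathcal A$ of integral one, put $w_h=h^{-3}w(\cdot/h)$, and split $\delta\rho=Y_{w_h}+(\delta\rho-w_h*\delta\rho)$. By (11), the first part contributes $O(1)$ at fixed $h$. In the second part, move the convolution onto $f_z(x)=a(z-x)A(x)$. For every $x$ we have $\int dz\,|f_z-w_h*f_z|(x)\le Ch$, and $|\delta\rho|$ has mean density $2\rho$. This part thus contributes at most $Ch\rho$. Letting $h\to0$ proves the first claim. The second follows by taking $\int a=1$ and integrating over $z$.

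Let $0\le\eta_K\le1$ be smooth and even, equal to one for $1/K\le|k|\le K$, and zero near $k=0$ and for $|k|\ge2K$. Define $\hat u_K=\eta_K\hat u$, $\phi=Y_{u_K}$ and $F=\nabla\phi$. Because $k^2\hat u^2=\lambda\hat v/2$,
$$
\mathbb E|F|^2\le\frac{\lambda\langle W\rangle}{2V}\le C\quad\text{uniformly in }K.\tag{13}
$$

The field $F$ is unbounded and must be cut off. Choose $P\in\mathcal A$ with $\hat P=1$ for $|k|\le2K$, and set
$$
Q(x)=\int\frac{Y_P(y)^2\,d^3y}{(1+|x-y|^2)^2}.
$$
This function has three properties.

- (a) $\mathbb EQ\le C_K$. The $x$-derivatives of $Q$ and its translates by bounded distances are bounded by multiples of $Q$.
- (b) If $\hat a=0$ for $|k|>2K$, then $Y_a=a*Y_P$, so $|Y_a|\le C_aQ^{1/2}$ by the Schwarz inequality.
- (c) Displacing one particle by $s$ changes $Q^{1/2}$ by at most $C_K\min(1,|s|)$, by the triangle inequality.

Put $\theta=\Theta(Q/R)$, where $0\le\Theta\le1$ is smooth, equals one on $[0,1]$, and vanishes beyond $2$. By (a) and (b), the product of $\theta$ with a locally Lipschitz function of the fields in (b) is admissible. Applying (12) to $1-\Theta(2Q/R)$ gives
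$$
\operatorname{Prob}[Q(x_1)\ge R]\le C_K/R+o(1).\tag{14}
$$
Since $R$ is arbitrary, (12) and (14) show that $Y_a(x_1)$ and $Y_a(z)$ have the same limiting distribution for every $a\in\mathcal A$.

We now complete a square. With $\mathcal D_j=\nabla_j+(\theta F)(x_j)$,
$$
\|\mathcal D_1\Psi\|^2=\frac{\langle T\rangle}N+\langle|\theta F|^2(x_1)\rangle-\big\langle\operatorname{div}_1[(\theta F)(x_1)]\big\rangle .
$$
By (12) and (13), the second term is at most $g\langle W\rangle/2N+o(1)$. In the third, $x_1$ occurs both as the argument of the fields and as one of their sources.

Differentiating the argument gives the admissible function $\operatorname{div}(\theta F)$. Its spatial mean is zero, so by (12) it contributes $o(1)$. Differentiating the source gives
$$
\theta(x_1)\,\frac1V\sum_kk^2\hat u_K+F\cdot\nabla_1\theta .
$$
By (b) and (c), the last term is bounded by $C_K$, and it vanishes unless $Q(x_1)\ge R$. With (14) we arrive at
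$$
0\le\|\mathcal D_1\Psi\|^2\le\frac{E'}N-\int_kk^2\hat u_K+\frac{C_K}R+o(1).
$$
The integral tends to $\varepsilon$ as $K\to\infty$. Together with (10), this proves
$$
\boxed{\,E'/N\to\varepsilon\,}\qquad\text{and}\qquad\lim_{K\to\infty}\limsup_{R\to\infty}\limsup_{\rho\to\infty}\|\mathcal D_1\Psi\|=0.\tag{15}
$$

**4.** The second statement in (15) determines the density fluctuations. Let
$$
\mathcal L=\Psi^{-1}(H-E)\Psi=-\sum_j\big(\Delta_j+2\nabla_j\ln\Psi\cdot\nabla_j\big).
$$
Take $a\in\mathcal A$ with $\hat a$ vanishing near $k=0$, and write $\omega a$ for the function with transform $\omega_k\hat a$. Then
$$
\mathcal LY_a(z)=-Y_{\Delta a}(z)+2\sum_j\nabla a_L(z-x_j)\cdot\Big[\frac{\mathcal D_j\Psi}\Psi-(\theta F)(x_j)\Big].
$$
Divide by $\rho$ and estimate in the norm $\mathbb E|\cdot|$. The first term vanishes by (11). The term with $\mathcal D_j$ is at most $2\|\nabla a\|_1\|\mathcal D_1\Psi\|$. By (12), the last term equals $-2\nabla a*(\theta F)+o(1)$, and by (13) dropping $\theta$ costs $O(\sqrt{C_K/R})$. For large $K$ we have $-2\nabla a*F=Y_{\omega a}$. Hence (15) gives
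$$
\mathbb E\,\big|\rho^{-1}\mathcal LY_a-Y_{\omega a}\big|\to0.\tag{16}
$$

We use this as in Stein's method [13]. Writing $a=\omega\tilde a$ and integrating by parts,
$$
\mathbb E\,Y_ae^{itY_a}=\frac{it}\rho\,\mathbb E\Big[e^{itY_a}\sum_j(\nabla a_L\cdot\nabla\tilde a_L)(z-x_j)\Big]+o(1).
$$
The function in the sum has bounded Fourier coefficients supported in a fixed ball. By (11), the sum divided by $\rho$ therefore converges in mean square to
$$
\sigma_a^2=\int_k\frac{k^2}{\omega_k}|\hat a|^2 .\tag{17}
$$
The characteristic function $G(t)=\mathbb Ee^{itY_a}$ thus satisfies $G'=-t\sigma_a^2G+o(1)$, uniformly for bounded $t$. So $Y_a(z)$, and with it $Y_a(x_1)$, becomes a centered Gaussian of variance $\sigma_a^2$.

The second moments converge as well. Use $\Psi$ as a trial state at the coupling $\lambda_1\rho$, apply (15), and let $\lambda_1\uparrow\lambda$. This gives
$$
\limsup\frac{\langle W\rangle}V\le2\frac{d\varepsilon}{d\lambda}=\int_k\frac{k^2\hat v}{\omega_k}.
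$$
Scale $a$ so that $|\hat a|^2<\hat v$, and define $a'$ by $\hat a'=\eta_K(\hat v-|\hat a|^2)^{1/2}$. Then $\mathbb EY_a^2+\mathbb EY_{a'}^2\le\langle W\rangle/V$. Fatou's lemma for $Y_{a'}$, followed by $K\to\infty$, gives $\limsup\mathbb EY_a^2\le\sigma_a^2$. Hence $\mathbb EY_a^2\to\sigma_a^2$, and $Y_a^2$ is uniformly integrable.

Now put $\hat a_t=e^{-t\omega_k}\hat a$. Duhamel's formula reads
$$
Y_{a_t}-e^{-t\mathcal L/\rho}Y_a=\int_0^te^{-(t-s)\mathcal L/\rho}\big(\rho^{-1}\mathcal LY_{a_s}-Y_{\omega a_s}\big)\,ds .
$$
The Markov semigroup contracts $L^1(\Psi^2)$ and $L^2(\Psi^2)$. The integrand is bounded in $L^1$ because $\langle T\rangle/N$ is bounded. By (16), the left side therefore tends to zero in $L^1$, while it stays bounded in $L^2$. By uniform integrability, its product with $Y_a$ has vanishing mean. Since $\mathbb EY_aY_{a_t}=\mathbb EY_{a_{t/2}}^2$, we obtain for all $t\ge0$
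$$
\boxed{\;\frac1{V^2}\sum_k|\hat a|^2\,\langle\Psi|\rho_k^\dagger\, e^{-t(H-E)/\rho}\rho_k|\Psi\rangle\to\int_k|\hat a|^2\,\frac{k^2}{\omega_k}\,e^{-t\omega_k}.\;}\tag{18}
$$
The dynamic structure factor thus converges weakly to a single line at the energy $\rho\omega_k$. This line is gapless, with sound velocity $\sqrt{2g\rho\hat v(0)}$.

**5.** We next calculate the density matrix. Fix $y$ and write $\Psi_s=\Psi(x_1+sy,x_2,\dots,x_N)$, so that
$$
\gamma(y)=\int\Psi_0\Psi_1=\langle\Psi_1/\Psi_0\rangle .
$$
Let $\phi^\circ(x)=\phi(x)-u_{K,L}(x-x_1)$ be the field without the source $x_1$, and put $S_s=\phi^\circ(x_1+sy)-\phi^\circ(x_1)$. Since $\nabla u_{K,L}(0)=0$,
$$
\partial_s\big(e^{S_s}\Psi_s\big)=e^{S_s}\,y\cdot(\mathcal D_1\Psi)_s ,
$$
provided that $\theta=1$ at the displaced particle in the displaced configuration. Let $\mathcal E$ be the event that this proviso and $|S_s|\le\Lambda$ hold for all $0\le s\le1$. Integration over $s$ gives
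$$
\big\|1_{\mathcal E}\,(\Psi_1-e^{-S_1}\Psi_0)\big\|\le e^{2\Lambda}|y|\,\|\mathcal D_1\Psi\|.\tag{19}
$$

By (a) and (c), the proviso holds for large $R$ whenever $Q(x_1)\le R/C_{K,y}$. Moreover,
$$
|S_s|\le|y|\int_0^1|F(x_1+s'y)|\,ds'+2u_{K,L}(0),
$$
and $u_{K,L}(0)$ is bounded uniformly in $K$. Apply (12) to the admissible function $\theta(x)\min\big(1,\Lambda^{-1}\int_0^1|F(x+sy)|ds\big)$. With (13) and (14) this gives
$$
\operatorname{Prob}[\mathcal E^c]\le C_y/\Lambda+C_{K,y}/R+o(1),\tag{20}
$$
where $C_y$ does not depend on $K$.

The exponent in (19) is
$$
S_1=\phi(x_1+y)-\phi(x_1)+u_{K,L}(0)-u_{K,L}(y).
$$
By (17), it becomes Gaussian with mean $\int_k\eta_K\hat u(1-\cos ky)$ and variance $\int_k\eta_K^2\hat u(1-\cos ky)$. Both tend to $\sigma^2=u(0)-u(y)$ as $K\to\infty$.

Let $\rho,R,K,\Lambda\to\infty$ in this order. Then (15), (19) and (20) show that $\Psi_1/\Psi_0$ converges in distribution to $e^{-S}$, where $S$ is Gaussian with mean and variance $\sigma^2$. Since $\langle(\Psi_1/\Psi_0)^2\rangle=1$, its mean converges too:
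$$
\boxed{\;\gamma(y)\to\exp\Big[-\tfrac12\big(u(0)-u(y)\big)\Big].\;}\tag{21}
$$

It remains to treat the two ends of the coupling range. For $\lambda=0$, monotonicity in $g$ and (10) give $E'/N\to0$. Hence $1-\gamma(y)\le y^2\langle T\rangle/2N\to0$.

For $\lambda=\infty$, note that $E'$ is concave in $g$, so $\langle W\rangle$ is nonincreasing. By (10), $\limsup\langle W\rangle/V\le2\varepsilon(\lambda_1)/\lambda_1$ for every finite $\lambda_1$. Since $\varepsilon\propto\sqrt\lambda$, we get $\langle W\rangle/V\to0$. Equations (11), (12) and (14) used only $\langle W\rangle\le CV$. They now show that every $Y_a(x_1)$ tends to zero in probability.

Let $y\neq0$, modulo the periods if $L$ is fixed. Choose an even $a\in\mathcal A$ with $a_L(0)-a_L(y)\to c>0$. Evaluate $Y_a$ at the undisplaced position $x_1$ in the two configurations that enter $\Psi_0\Psi_1$. The two values differ by $c+o(1)$, so one of them exceeds $c/3$ in modulus. Each alternative has vanishing probability in its own state, the second because translates of $a$ also lie in $\mathcal A$. The Schwarz inequality gives $\gamma(y)\to0$. Thus (21) holds for all $0\le\lambda\le\infty$.

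**6.** To extract the physical consequences, we introduce Bogoliubov's quantities
$$
E_k=\sqrt{k^4+2g\rho\hat vk^2},\qquad n_k=\frac{(E_k-k^2)^2}{4k^2E_k}.
$$
We have $n_k/\rho\to\hat u/2$ and $n_k/\rho\le\sqrt{2g\hat v/\rho}\,/4|k|$. By dominated convergence, or Fatou's lemma if $\lambda=\infty$, the exponent in (1) converges to that in (21). Every sequence of couplings has a subsequence on which $g/\rho$ converges in $[0,\infty]$. This proves (1) for each $y$, uniformly in $g$. In the same way (15) gives, uniformly for bounded $g/\rho$,
$$
E=\frac{gN(N-1)\hat v(0)}{2V}+\frac12\sum_{k\ne0}\big(E_k-k^2-g\rho\hat v\big)+o(N).\tag{22}
$$

Bogoliubov's energy and sound velocity thus remain correct at macroscopic depletion, but his depletion formula does not. It would give the depleted fraction
$$
D=\frac14\int\!\frac{d^3k}{(2\pi)^3}\frac{\sqrt{2\lambda\hat v(k)}}{|k|},
$$
which can exceed one. For $v=e^{-x^2/2}$, for example, $D=(2\pi)^{-5/4}\sqrt{2\lambda}$.

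The true condensate fraction is $N_0/N=V^{-1}\int\gamma$. At fixed $L$, its limit is the spatial mean of (21). For finite $\lambda$ and $L\to\infty$, the function $u$ stays bounded, $u(0)\to2D$, and $V^{-1}\int u^2=V^{-2}\sum_{k\neq0}\hat u^2\to0$. Therefore
$$
\boxed{\;\lim_{L\to\infty}\lim_{\rho\to\infty}\frac{N_0}N=e^{-D}.\;}\tag{23}
$$
For $\lambda=\infty$ the inner limit is already zero.

Now take the thermodynamic limit first, with $\lambda<\infty$. Since $\gamma$ is the characteristic function of the momentum distribution, Lévy's continuity theorem shows that this distribution converges weakly to
$$
e^{-D}\Big(\delta_0+\mu+\frac{\mu*\mu}{2!}+\dots\Big),\qquad d\mu=\frac{\hat u(k)}2\frac{d^3k}{(2\pi)^3}.\tag{24}
$$
Its only atom has weight $e^{-D}$. The fraction of particles with $|k|<k_0$ therefore tends to $e^{-D}+O(k_0^2)$, and $\limsup N_0/N\le e^{-D}$. The depletion does not saturate at any value below one.

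States that are Gaussian in the field operators, as in the lowest order of [6], cannot reproduce these results. (Their high-density energy is also studied in [14].) Suppose $v\ge0$, and consider a homogeneous state of this kind in infinite volume. Let it have condensate density $\rho_0$, occupations $m_k$, uncondensed density $\rho_u=\int_km_k$, and pair amplitudes $|\alpha_k|^2\le m_k(1+m_k)$. Wick's theorem gives
$$
\frac{\langle W\rangle}V=\rho_0\int_k\hat v\,(1+2m_k+2\operatorname{Re}\alpha_k)+v(0)\rho_u+\int v\,\big(|m(x)|^2+|\alpha(x)|^2\big)\,d^3x .
$$
The first bracket is at least $1/(2+4m_k)$. By the Schwarz inequality,
$$
\frac{\langle W\rangle}V\ge\frac{c\rho_0}{1+\rho_u}+v(0)\rho_u\ge c'\sqrt\rho .\tag{25}
$$
For $0<\lambda<\infty$, every such state thus misses the exact energy per particle by at least a multiple of $\sqrt\rho$.

On the other hand, choose $m_k=t$ and $\alpha_k=-\sqrt{t(1+t)}$ for $|k|\le K$, and zero elsewhere. Taking $t$ and $K$ large shows that the Gaussian minimum of $\langle H'\rangle/N$ is $o(\rho)$. By (25), the optimal Gaussian state then has $\rho_u/\rho\to0$, whereas the true depletion is $1-e^{-D}$.

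**7.** The small parameter of this theory is the inverse number of particles within the range of the potential, which is why the coupling can be arbitrary. Our results concern this dense regime at zero temperature. They do not decide the resonant contact limit or the transition temperature discussed in [6], and we have not estimated rates of convergence. Equation (18) locates the spectral weight of density fluctuations and does not exclude lower states of vanishing weight.

When the thermodynamic limit is taken first, (24) establishes condensation in the generalized sense of an arbitrarily small momentum ball. We have not proved that this weight sits in the single mode $k=0$ in that order of limits. For the single mode we have the upper bound $e^{-D}$, and the equality (23) in the opposite order. Closing this gap would require a long-distance argument such as the one developed for dilute gases in [10].

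**References**

[1] A. Bijl, Physica **7**, 869 (1940); N. N. Bogoliubov and D. N. Zubarev, Sov. Phys. JETP **1**, 83 (1955).

[2] L. Reatto and G. V. Chester, Phys. Rev. **155**, 88 (1967).

[3] V. N. Popov, *Functional Integrals in Quantum Field Theory and Statistical Physics* (Reidel, 1983); C. Mora and Y. Castin, Phys. Rev. A **67**, 053615 (2003).

[4] N. N. Bogoliubov, J. Phys. (USSR) **11**, 23 (1947).

[5] Yu. E. Lozovik, I. L. Kurbakov, G. E. Astrakharchik, and J. Boronat, arXiv:2007.16050.

[6] H. Kleinert, *Strong-Coupling Bose-Einstein Condensation*, arXiv:1105.5115.

[7] A. Giuliani and R. Seiringer, J. Stat. Phys. **135**, 915 (2009).

[8] H.-T. Yau and J. Yin, arXiv:0903.5347; S. Fournais and J. P. Solovej, Ann. Math. **192**, 893 (2020); G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, and B. Schlein, arXiv:2603.13084 and arXiv:2609.25314.

[9] R. Seiringer, Commun. Math. Phys. **306**, 565 (2011); J. Dereziński and M. Napiórkowski, Ann. Henri Poincaré **15**, 2409 (2014); C. Boccato, C. Brennecke, S. Cenatiempo, and B. Schlein, Acta Math. **222**, 219 (2019).

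[10] OpenAI, *Ground-state condensation in the dilute hard-sphere gas* and *Quantum Depletion for Fixed Bounded Repulsive Potentials*, preprints (2026), github.com/openai/math.

[11] T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).

[12] S. Farhat, D. Périce, and S. Petrat, arXiv:2603.29562.

[13] C. Stein, Proc. Sixth Berkeley Symp. Math. Statist. Probab. **2**, 583 (1972).

[14] N. Mokrzański and B. Pałuba, arXiv:2401.14809.
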